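\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\ld}{\mathsf{d}}
\newcommand{\ochi}{\overline{\chi}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}

\begin{document}

\title{One-level density with large support for characters of every fixed order over function fields}
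\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $\ell\geq 3$ and a prime power $q\equiv 1\pmod{2\ell}$. We compute, with a power saving, the one-level density of zeros of the $L$--functions of the $\ell^{\text{th}}$ residue symbols with square-free modulus in $\F_q[t]$. The Fourier transform of the test function may be supported in $(-v,v)$, where $v\geq\max\{6/5,\sqrt q/(2e)\}$ for all $q$ and $\ell$. Moreover $v\geq 4/3$ if $\ell=3$ or $q\geq 19$, and $v>2$ if $q>64$. This improves a theorem of David, Florea and Lal\'in for every pair $(q,\ell)$. As $\ell\to\infty$ their support shrinks to $(-1,1)$, while ours exhausts the real line. The main tool is an explicit bound for the homology of a quantum shuffle algebra, which is strong enough to be used over small fields.
\end{abstract}

\maketitle

\section{Introduction}

The density conjecture of Katz and Sarnak \cite{KS} describes the zeros near the central point in a family of $L$--functions. Progress towards it is measured by the support allowed for the Fourier transform of the test function. For quadratic characters, the support $(-2,2)$ was reached by \"Ozl\"uk and Snyder \cite{OS} under GRH, and by Rudnick \cite{Rud} over $\F_q[t]$; see also \cite{BF}. Using the homological stability theorems of \cite{BDPW,MPPRW}, Wang \cite{Wang} obtained any given support in the quadratic family once $q$ is sufficiently large. For suitable fixed $q$, Koymans, Pagano and Shusterman \cite{KPS} have shown that almost all imaginary quadratic $L$--functions are non-zero at the central point.

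For characters of order $\ell\geq3$, the Riemann Hypothesis gives the support $(-1,1)$, and the known extensions rely on cancellation among Gauss sums. Over number fields, such extensions are due to David and G\"ulo\u{g}lu \cite{DG} for $\ell=3$ and to Gao and Zhao \cite{GZ} for $\ell=4$, under GRH. Unconditional positive proportions of non-vanishing have been obtained from mollified moments in \cite{DDDS,CDD} for $\ell=3,4$, and by Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} for all $\ell\geq3$. Over function fields, geometric approaches to non-vanishing appear in \cite{ELS,Kim}. David, Florea and Lal\'in \cite{DFL} computed the one-level density for every $\ell$, and their theorem is the subject of this article.

Throughout, $\ell\geq3$ and $q\equiv1\pmod{2\ell}$ are fixed. Let $\cM_d$ be the set of monic polynomials of degree $d$ in $\F_q[t]$, let $\cH_d$ be its square-free subset, and let $\chi_c=\left(\frac{\cdot}{c}\right)_\ell$. For $\ell\nmid d$, the family is $\mathcal F_\ell(d)=\{\chi_c: c\in\cH_d\}$, and its $L$--functions factor as
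\[
\mathcal L(u,\chi_c)=\prod_{j=1}^{d-1}\big(1-q^{1/2}e^{-2\pi i\theta_{c,j}}u\big).
\]
For an even Schwartz function $\phi$, put
\[
\Sigma(\phi,\chi_c)=\sum_{j=1}^{d-1}\sum_{k\in\Z}\phi\big((d-1)(\theta_{c,j}-k)\big).
\]
By \cite[Theorem 1.1]{DFL}, the average $\langle\Sigma(\phi,\chi_c)\rangle_{\mathcal F_\ell(d)}$ is $\widehat\phi(0)+O(1/d)$ when $\widehat\phi$ is supported in $(-v,v)$. There $v=6/5$ for $\ell=3$ and $v=26/23$ for $\ell=4$, while for $\ell\geq5$ the value of $v$ is smaller still and is $1+O(1/\ell)$.

To state our result, we define a quantity which does not depend on $\ell$:
\begin{equation}\label{vq}
v_q=1+\sup\left\{\frac{\log(r\sqrt q)}{-\log(1-2r)}\ :\ 0<r<\min\{1/2,\,q^{-1/3}\}\right\}.
\end{equation}

\begin{theorem}\label{main}
Let $\ell\geq3$, $q\equiv1\pmod{2\ell}$ and $\ell\nmid d$. Suppose that $\phi$ is an even Schwartz function with $\widehat\phi$ supported in $(-v,v)$, where
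\[
v=\begin{cases}\max\{v_q,\,4/3\}&\ell=3,\\ \max\{v_q,\,6/5\}&\ell\geq4.\end{cases}
\]
Then there is $\theta>0$, independent of $d$, such that
\[
\langle\Sigma(\phi,\chi_c)\rangle_{\mathcal F_\ell(d)}=\widehat\phi(0)-\frac{2}{d-1}\sum_{\pi}\sum_{k\geq1}\frac{\deg(\pi)}{|\pi|^{k\ell/2}(1+|\pi|^{-1})}\,\widehat\phi\Big(\frac{k\ell\deg(\pi)}{d-1}\Big)+O(q^{-\theta d}),
\]
where $\pi$ runs over monic irreducible polynomials and $|\pi|=q^{\deg(\pi)}$. In particular, the average is $\widehat\phi(0)+O(1/d)$.
\end{theorem}

\begin{corollary}\label{cor}
As $d\to\infty$ with $\ell\nmid d$, the proportion of $\chi\in\mathcal F_\ell(d)$ with $L(1/2,\chi)\neq0$ is at least $1-1/v-o(1)$. Here $1-1/v\geq\max\{1/6,\,1-2e/\sqrt q\}$ in all cases, and $1-1/v\geq1/4$ if $\ell=3$ or $q\geq19$.
\end{corollary}

\begin{remark}\label{size}
Keeping $r\sqrt q$ fixed in \eqref{vq} shows that $v_q$ increases with $q$. Some lower bounds are as follows.
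\[
\begin{array}{c|cccccccc}
q&7&13&17&19&29&67&101&1009\\\hline
r&0.46&0.407&0.38&0.369&0.325&0.245&0.21&0.0787\\
v_q>&1.07&1.22&1.31&1.35&1.53&2.03&2.37&6.34
\end{array}
\]
We also have $v_q\geq\sqrt q/(2e)$. For $q\leq64$ this follows from the table. Otherwise use $-\log(1-2r)\leq 2r/(1-2r)$, with $r=2/\sqrt q$ if $q<e^6$ and $r=e/\sqrt q$ if $q>e^6$. Since $q>2\ell$, the support tends to infinity and the proportion of non-vanishing tends to $1$ as $\ell\to\infty$, even for the least admissible $q$. The proportion in \cite{DFL} tends to $0$.
\end{remark}

\begin{remark}
The density conjecture predicts that no restriction on the support is needed. We do not prove this for any fixed $q$. For primes of degree $n$, our argument weighs roughly $2^d\binom nd$ cohomology classes against a saving of $q^{d/2}$, and it makes no use of cancellation among Frobenius eigenvalues.
\end{remark}

The proof rests on two estimates. For $\nu=(\alpha,\beta,\gamma,\delta)\in\Z_{\geq0}^4$, let
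\[
S(\nu)=\sum_{a\in\cM_\alpha}\sum_{b\in\cM_\beta}\sum_{c\in\cM_\gamma}\sum_{D\in\cM_\delta}\mu(a)\mu(D)\chi_{cD^2}(ab).
\]

\begin{theorem}\label{charsum}
Let $x_1,x_2,y>0$ satisfy
\begin{equation}\label{domain}
x_1(1+y)+x_2y<1
\end{equation}
and $\max\{x_1,x_2\}\,y<q^{-1/3}$. There is a constant $C$ such that, whenever $\ell\nmid\gamma+2\delta$,
\[
S(\nu)\ll C^\delta\Big(q^{(\alpha+\beta+\gamma)/2}x_1^{-\alpha}x_2^{-\beta}y^{-\gamma}+q^{\gamma+(\alpha+\beta)/\ell}\Big).
\]
\end{theorem}

We call a function on monic polynomials \emph{standard} if it is a Dirichlet convolution $\lambda_1*\lambda_2$, where each $\lambda_i$ is one of $1,\mu,\Lambda$ restricted to some set of degrees.

\begin{theorem}\label{bilinear}
Let $A\geq B$ and $X$ be powers of $q$, and put $N=AB$ and $V=N/X$. Suppose that $X\leq N$, that $D$ is monic with $|D|\leq N$, and that $\rho(a),\lambda(b)\ll N^\varepsilon$. Then, summing over monic polynomials,
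\[
\sum_{|c|=X}\sum_{|a|=A}\sum_{|b|=B}\rho(a)\lambda(b)\chi_{cD^2}(ab)\ll N^\varepsilon\big(XN^{1/3}+(XN\Delta)^{1/2}\big)
\]
with $\Delta=A+N^{2/3}V+N^{3/4}V^{1/2}$. If $\ell=3$ and $\lambda$ is standard, we may instead take $\Delta=A+N^{1/2}V+N^{2/3}V^{1/3}|D|^{1/6}$.
\end{theorem}

From these we obtain the mean trace of each power of Frobenius in the relevant range.

\begin{theorem}\label{traces}
Let $v'<v$. There is $\theta>0$ such that, for $\ell\nmid d$ and $1\leq n\leq v'd$,
\[
\frac1{|\cH_d|}\sum_{c\in\cH_d}\sum_{f\in\cM_n}\Lambda(f)\chi_c(f)=\sum_{\pi:\ \ell\deg(\pi)\mid n}\frac{\deg(\pi)}{1+|\pi|^{-1}}+O\big(q^{n/2-\theta d}\big).
\]
\end{theorem}

\subsection{Main ideas}
As in \cite{DFL}, we detect square-free moduli by a sum over $D^2$, and use the Weil bound to keep $\deg(D)$ small. The identity $\Lambda=\mu*\deg$ then leads to the sums $S(\nu)$. These are controlled by the homology of a subalgebra $\fA$ of a quantum shuffle algebra. This link between configuration spaces and shuffle algebras is due to Ellenberg, Tran and Westerland \cite{ETW}; see also \cite{KSch}. Hoang \cite{Hoang} applied it to character sums of resultants, and vanishing lines for such homology groups are proved in \cite{ES,Ma}.

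A vanishing line, together with an exponential bound for Betti numbers, is useful only for large $q$. We instead bound the whole Poincar\'e series of $\fA$. It matters here that $b$ and $c$ need not be square-free, since this makes $\fA$ much smaller. We view words as lattice paths and split $\fA$ according to the slopes of their convex hulls. This factorization of paths goes back to Spitzer \cite{Spitzer}, and slope decompositions of other shuffle algebras appear in the work of Negu\c{t} \cite{Negut}. Each slope is then split into Lyndon words, following \cite{Radford,Reu,Leclerc}. The result is an infinite product, some of whose poles would prevent any saving. Those coming from the complete sums over $b$ and $c$ are removed by comparison with large degrees. The others are removed by showing that certain elements of $\fA$ have non-zero square.

For the smallest fields we add Vaughan's identity, as in \cite{HBP,DFL}, but we apply it before Poisson summation. The Type I terms are then covered by Theorem \ref{charsum}. For $\ell=3$, the Gauss sums in the Type II terms cancel after a second Poisson summation, and the Riemann Hypothesis applies to what remains. This last idea comes from Heath-Brown \cite{HB} and Dunn and Radziwi\l\l\ \cite{DR}.

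\subsection{Overview of this article}
Section \ref{background} recalls the facts we need about characters and Gauss sums. Section \ref{shuffle} relates $S(\nu)$ to $\fA$, and Section \ref{homology} bounds the homology of $\fA$. Theorems \ref{charsum} and \ref{bilinear} are proved in Sections \ref{proofcharsum} and \ref{typeII}, and the remaining statements in Section \ref{proofs}.

\section{Background and setting}\label{background}

Polynomials are monic unless they denote residue classes. Implied constants may depend on $q$, $\varepsilon$ and the other fixed parameters, and $\varepsilon>0$ may change from line to line. Our hypotheses give $q\geq7$ and the reciprocity law $\chi_a(b)=\chi_b(a)$. The character $\chi_a$ is principal only if $a$ is an $\ell^{\text{th}}$ power.

Let $\xi$ be a non-principal character modulo $Q$. The Riemann Hypothesis for curves gives
\begin{equation}\label{weil}
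\Big|\sum_{f\in\cM_k}\Lambda(f)\xi(f)\Big|\leq\deg(Q)\,q^{k/2}.
\end{equation}
Together with the trivial bound $q^k$, this shows that $\log\mathcal L(u,\xi)=o(\deg (Q))$ on the circle $|u|=q^{-1/2-\varepsilon}$. Hence we have the Lindel\"of bounds
\begin{equation}\label{lindelof}
\sum_{f\in\cM_k}\xi(f),\quad\sum_{f\in\cM_k}\mu(f)\xi(f),\quad\sum_{f\in\cH_k}\xi(f)\ \ll\ q^{(1/2+\varepsilon)k}|Q|^\varepsilon.
\end{equation}

For any character $\xi$ modulo $f$, let $G(w,\xi)=\sum_{a\pmod f}\xi(a)e_q(wa/f)$, where $e_q$ is the Hayes exponential. Fourier expansion modulo $f$ gives the Poisson formula
\begin{equation}\label{poisson}
\sum_{c\in\cM_k}\xi(c)=\frac{q^k}{|f|}\Big(G(0,\xi)+\sum_{0\leq j<\deg(f)-k}\omega_j\sum_{w\in\cM_j}G(w,\xi)\Big).
\end{equation}
Here $|\omega_j|<q$, and $\omega_j$ depends only on $j$, $k$, $\deg(f)$ and the restriction of $\xi$ to $\F_q^*$. For $\xi=\chi_f$, that restriction depends only on $\deg(f)$.

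Write $G(w,f)=G(w,\chi_f)$ and $g(f)=G(1,f)/|f|^{1/2}$. We use the following elementary facts; see \cite[Section 3]{DFL}. We have $|g(f)|=\mu^2(f)$ and $|G(w,f)|\leq|f|^{1/2}|(w,f)|^{1/2}$. If $(w,f)=1$, or if $f$ is square-free, then $G(ww',f)=\ochi_f(w)G(w',f)$. If $(f_1,f_2)=1$, then $G(w,f_1f_2)=\chi_{f_1}(f_2)^2G(w,f_1)G(w,f_2)$. In particular, for all $f_1,f_2$,
\begin{equation}\label{twisted}
g(f_1f_2)=\chi_{f_1}(f_2)^2g(f_1)g(f_2).
\end{equation}

Finally, for $\ell=3$ and all monic $f,R$, we have
\begin{equation}\label{kubota}
\sum_{\substack{w\in\cM_k\\(w,R)=1}}g(w)\ochi_f(w)\ll q^{(5/6+\varepsilon)k}|f|^{1/12}|fR|^\varepsilon.
\end{equation}
For $R=1$, this follows by Perron's formula from the convexity bound for the generating series of cubic Gauss sums; see \cite[Section 3]{DFL22}, or \cite[Corollary 5.4]{DFL} with $a=1$ and $\sigma=4/3+\varepsilon$. The general case follows by M\"obius inversion and \eqref{twisted}.

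\section{Character sums and a shuffle algebra}\label{shuffle}

\subsection{The algebra}
Let $\zeta$ be a root of unity. We consider words in four letters $\la,\lb,\lc,\ld$. The degree of a word is the vector $\nu=(\alpha,\beta,\gamma,\delta)$ which counts these letters, and $|\nu|$ is the sum of its entries. Define the bicharacter
\[
\sigma(\nu,\nu')=(-1)^{\beta\beta'+\gamma\gamma'}\zeta^{(\gamma+2\delta)(\alpha'+\beta')},
\]
which we also apply to words through their degrees. The quantum shuffle product $u*u'$ is a weighted sum over all interleavings of $u$ and $u'$. An interleaving receives a factor $\sigma(\mathsf x,\mathsf x')$ each time a letter $\mathsf x'$ of $u'$ is placed before a letter $\mathsf x$ of $u$.

We call $\la,\lb$ \emph{horizontal} and $\lc,\ld$ \emph{vertical}. The horizontal \emph{blocks} are
\[
\la^i\quad(i\geq1),\qquad[\la^i\lb]:=\sum_{k=0}^i\la^k\lb\la^{i-k}\quad(i\geq0).
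\]
The vertical blocks $\ld^i$ and $[\ld^i\lc]$ are defined in the same way. A \emph{monomial} is a concatenation, possibly empty, of blocks which are alternately horizontal and vertical. Let $\fA=\fA(\zeta)$ be the complex vector space with the monomials as basis.

\subsection{The variety}
Let $X_\nu$ be the variety of quadruples $(a,b,c,D)$ of monic polynomials of degrees $\alpha,\beta,\gamma,\delta$, with $a$ and $D$ square-free and $\Res(cD^2,ab)\neq0$. Let $\mathcal K_\zeta$ be the pullback under this resultant of the rank one local system on $\C^*$ with monodromy $\zeta^{-1}$. Let $\mathcal V_\zeta$ be its twist by the sign characters attached to the roots of $a$ and of $D$. From now on $z=\sqrt q$, and we put
\[
\cB_\zeta(\nu)=\sum_iz^i\dim H^i_c(X_\nu(\C),\mathcal V_\zeta).
\]
By Galois conjugation, these dimensions depend only on the order of $\zeta$.

\begin{lemma}\label{bar}
The space $\fA$ is closed under $*$, and for every integer $j$,
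\[
\dim H_c^{|\nu|+j}(X_\nu(\C),\mathcal V_\zeta)=\dim\Tor_j^{\fA}(\C,\C)_\nu.
\]
\end{lemma}

\begin{proof}
We adapt the Fox--Neuwirth cells used in \cite{ETW,Hoang}. Label the roots $\tau_i$ of $a,b,c,D$, and give each the corresponding letter. The resultant is $\prod(\tau_k-\tau_i)^{m_k}$, taken over horizontal $i$ and vertical $k$, with $m_k=1$ for $\lc$ and $m_k=2$ for $\ld$. Let $Y_\nu\subset\C^{|\nu|}$ be the set where it is non-zero, and let $\Gamma=S_\alpha\times S_\beta\times S_\gamma\times S_\delta$. The $\mathrm{sgn}_\alpha\mathrm{sgn}_\delta$-isotypic part of the direct image of $\mathcal K_\zeta$ from $Y_\nu$ to $Y_\nu/\Gamma$ is $\mathcal V_\zeta$ extended by zero. By duality, it suffices to compute the same isotypic part of the Borel--Moore homology of $Y_\nu$ with coefficients in $\mathcal K_\zeta^\vee$.

Group the $\tau_i$ into columns according to their real parts. A cell is specified by the ordered partition into columns and, within each column, by the relative position of each horizontal and each vertical point. A cell with $j$ columns is convex and relatively open, of dimension $|\nu|+j$. The union of the cells with at most $j$ columns is closed in $Y_\nu$. Thus the cellular complex computes Borel--Moore homology.

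Orient a cell by the real parts of its columns, from left to right, followed by the imaginary parts of the $\tau_i$ in the order of their labels. Trivialize the local system on it by taking $\arg(\tau_k-\tau_i)\in[-\pi/2,3\pi/2)$. The boundary of a cell is the alternating sum, over pairs of adjacent columns, of all cells obtained by merging the pair. During a merger, the chosen argument jumps exactly when $k$ is in the left column, $i$ is in the right column, and $\tau_k$ ends below $\tau_i$. Each such pair contributes a factor $\zeta^{m_k}$.

Now replace each column by the sum of the linear orders compatible with it, read from top to bottom. This embeds the cellular complex in the complex of ordered partitions into linearly ordered sets, whose differential shuffles adjacent sets with the factors above. The group $\Gamma$ changes orientations by the product of all four signs. Passing to the isotypic part therefore makes the labels of $\la$ and of $\ld$ symmetric, and those of $\lb$ and of $\lc$ alternating. The larger complex becomes the degree $\nu$ part of the reduced bar complex for $*$.

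Under this identification, a column becomes zero if a run of horizontal points contains two $\lb$'s, or a run of vertical points contains two $\lc$'s. Otherwise it becomes a non-zero multiple of a monomial. Since taking isotypic parts is exact, the tensors of non-empty monomials span a subcomplex which computes the required homology. The case of two columns shows that $\fA$ is closed under $*$, and the subcomplex is then the reduced bar complex of $\fA$.
\end{proof}

\begin{lemma}\label{deligne}
If $\zeta$ has order $\ell$, then $|S(\nu)|\leq\cB_\zeta(\nu)$.
\end{lemma}

\begin{proof}
The symbol $\chi_{cD^2}(ab)$ is a character of $\F_q^*$ of order $\ell$ evaluated at $\Res(cD^2,ab)$. For square-free $a$, the number $(-1)^{\deg(a)}\mu(a)$ is the sign of Frobenius on the roots of $a$. So $\pm S(\nu)$ is the sum over $X_\nu(\F_q)$ of the trace function of the \'etale version of $\mathcal V_\zeta$. By the trace formula and Deligne's theorem \cite{Del}, it is at most $\sum_iq^{i/2}\dim H_c^i$ in absolute value.

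It remains to compare dimensions in the two characteristics. Stratify $Y_\nu$ according to which coordinates coincide. The strata are ordered configuration spaces of the affine line. Each is the complement of a relative normal crossings divisor in a smooth proper $\Z$-scheme, and the Kummer sheaf is tame in characteristics prime to $\ell$. By \cite[\S4.7]{Katz}, the compactly supported cohomology of each stratum is lisse over $\Z[\zeta,1/\ell]$. The same then holds for $Y_\nu$, and for each isotypic summand of its cohomology.
\end{proof}

\begin{lemma}\label{stable}
Let $\zeta$ have order $\ell$.
\begin{itemize}
\item[(i)] If $\gamma>\alpha+\beta$, then $\cB_\zeta(\nu)=\cB_1(\alpha,\frac{\alpha+\beta}{\ell}-\alpha,\gamma,\delta)$. The right side is read as $0$ unless its second entry is a non-negative integer.
\item[(ii)] If $\beta>\gamma+\delta$ and $\ell\nmid\gamma+2\delta$, then $\cB_\zeta(\nu)=0$.
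\end{itemize}
\end{lemma}

\begin{proof}
The fiber of the map which forgets $c$ is $\mathrm{Sym}^\gamma U$, where $U$ is the complement in $\C$ of the roots of $ab$. If $ab$ is not an $\ell^{\text{th}}$ power, its Kummer system on $U$ is non-trivial. That system then has only $H_c^1$, of dimension at most $\alpha+\beta$. By the K\"unneth formula, the cohomology of the fiber is $\bigwedge^\gamma H^1_c=0$.

We may therefore restrict to the closed set where $ab$ is an $\ell^{\text{th}}$ power. As $a$ is square-free, this means that $b=a^{\ell-1}b_0^\ell$ with $b_0$ monic. Using $b_0$ as a coordinate identifies this set with the variety on the right of (i), and $\mathcal K_\zeta$ becomes trivial. For (ii), forget $b$ instead, and note that $cD^2$ is never an $\ell^{\text{th}}$ power.
\end{proof}

\section{The homology of the shuffle algebra}\label{homology}

Fix $x_1,x_2,y>0$ satisfying \eqref{domain}, and let $r=\max\{x_1,x_2\}\,y$. For $0<\eta<1$, give an element of degree $\nu$ the weight $\wt(\nu)=x_1^\alpha x_2^\beta y^\gamma\eta^\delta$. A \emph{hook} is a horizontal block followed by a vertical block. The total weight of all hooks is
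\[
\Theta=\frac{x_1+x_2}{1-x_1}\cdot\frac{y+\eta}{1-\eta}.
\]
By \eqref{domain}, we can fix $\eta$ so small that $\Theta<1$ and that every hook containing $\ld$ has weight less than $\min\{r,1/z\}$. All hooks then have weight at most $r$.

For a connected graded algebra $R$, a graded right module $M$ and a graded left module $M'$, let
\[
p_R(\nu;M,M')=\sum_jz^j\dim\Tor^R_j(M,M')_\nu,\qquad P_R(M,M')=\sum_\nu p_R(\nu;M,M')\wt(\nu).
\]
We write $P_R$ for $P_R(\C,\C)$. Suppose that $w$ spans a homogeneous component of $R$ which contains no non-zero product of elements of positive degree. We let $M_w=\C\oplus\C w$ be the quotient of $R$ by all components of degree other than $0$ and $\deg(w)$. It is an extension of $\C$ by $\C w$, which gives an exact sequence
\begin{equation}\label{les}
\begin{split}
\Tor_j(M_w,M')_\nu\to\Tor_j(\C,M')_\nu&\xrightarrow{\partial}\Tor_{j-1}(\C,M')_{\nu-\deg(w)}\\
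&\to\Tor_{j-1}(M_w,M')_\nu\to\cdots.
\end{split}
\end{equation}
There is a similar sequence in the second variable.

\begin{proposition}\label{poincare}
Assume either that $\zeta^2\neq1$ and $r<q^{-1/3}$, or that $r<q^{-1/2}$. Then $P_\fA(M_\lc,M_\lb)<\infty$. Here $M_\lc$ may be replaced by $\C$ if $zy<1$, and $M_\lb$ may be replaced by $\C$ if $zx_2<1$.
\end{proposition}

We will use two standard facts. First, passing to the associated graded objects of a multiplicative filtration cannot decrease $\dim\Tor_j(M,M')_\nu$, as one sees by filtering the finite-dimensional bar complex. For the filtrations below, the graded module of $M_w$ is again $M_w$. Second, suppose that $R$ is a tensor product of graded algebras which commute up to bicharacters of the degrees. Then $P_R$ is multiplicative on tensor products of modules, since the tensor product of free resolutions is a free resolution; see \cite{BO}.

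\subsection{Slopes}
Attach to a word the lattice path from the origin with a step $(1,0)$ for each horizontal letter and a step $(0,1)$ for each vertical letter. All words in a monomial have the same path. For $0<s<\infty$, a word has \emph{slope} $s$ if its path ends on the line $Y=sX$ and never rises above it. Words with only horizontal letters have slope $0$, and those with only vertical letters have slope $\infty$. Every point on the path of a shuffle of $u$ and $u'$ is a sum of points on the paths of $u$ and $u'$. Hence the monomials of slope $s$, with the empty one, span a subalgebra $\fA_s$. In particular,
\[
\fA_0=\C[\la]\otimes\C[\lb]/(\lb^2),\qquad\fA_\infty=\C[\ld]\otimes\C[\lc]/(\lc^2).
\]

\begin{lemma}\label{slopes}
For $M\in\{\C,M_\lc\}$ and $M'\in\{\C,M_\lb\}$,
\[
P_\fA(M,M')\leq P_{\fA_\infty}(M,\C)\,P_{\fA_0}(\C,M')\prod_{0<s<\infty}P_{\fA_s}.
\]
\end{lemma}

\begin{proof}
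Cutting a path at the vertices of its upper convex hull writes each word uniquely as $u=\prod_su_s$, where $u_s$ has slope $s$ and the slopes decrease from left to right. Each cut lies after a vertical step and before a horizontal one, so it does not split a block. Thus concatenation identifies $\bigotimes_s\fA_s$ with $\fA$ as a vector space.

For $0<\theta<1$, let $h_\theta(u)$ be the maximum of $\theta Y-(1-\theta)X$ on the path of $u$, and let $h(u)=\int_0^1h_\theta(u)\,d\theta$. If $w$ is a shuffle of $u$ and $u'$, then $h_\theta(w)\leq h_\theta(u)+h_\theta(u')$. So $h$ defines a multiplicative filtration of $\fA$.

By continuity, $h(w)=h(u)+h(u')$ if and only if equality holds for every $\theta$. For all but finitely many $\theta$, the maxima for $u$ and $u'$ are attained at unique points, and equality says that the shuffle passes through both points at the same moment. This holds for all such $\theta$ exactly when each $u_s$ is shuffled with $u_s'$ and the results are concatenated. The product in the associated graded algebra is therefore
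\[
\prod_{s<s'}\sigma(u_s,u'_{s'})\cdot\prod_s(u_s*u_s').
\]
This is a twisted tensor product of the $\fA_s$, and the lemma follows.
\end{proof}

\subsection{Lyndon words}
Let $0<s<\infty$. Call a non-empty monomial of slope $s$ \emph{primitive} if its path meets $Y=sX$ only at its endpoints. Each monomial of slope $s$ is uniquely a concatenation of primitive ones. Order the primitive monomials arbitrarily, and let $\mathcal W_s$ be the set of Lyndon words in this alphabet. For $l\in\mathcal W_s$, let $o=o(l)$ be the order of the root of unity $\sigma(l,l)$, and put
\[
P_l=\begin{cases}1+z\wt(l)&o=1,\\[2pt] (1+z\wt(l))(1+z\wt(l)^o)\sum_{k\geq0}(q\wt(l)^o)^k&o\geq2.\end{cases}
\]

\begin{lemma}\label{lyndon}
We have $P_{\fA_s}\leq\prod_{l\in\mathcal W_s}P_l$. If $w\in\mathcal W_s$ is a hook without $\ld$ and $o(w)=2$, then
\[
P_{\fA_s}(M_w,\C)\leq(1+z\wt(w)^2)\prod_{l\in\mathcal W_s,\ l\neq w}P_l.
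\]
\end{lemma}

\begin{proof}
A shuffle of two words of slope $s$ is on the line only when both words are. So the number of primitive factors is subadditive, with equality exactly for the shuffles which keep every primitive factor intact. Filtering by this number replaces $\fA_s$ by the quantum shuffle algebra whose letters are the primitive monomials, with the same $\sigma$.

Write words in this new alphabet as non-increasing products $u=\prod l^{n_l}$ and $u'=\prod l^{n'_l}$ of Lyndon words, and let $u\circ u'=\prod l^{n_l+n_l'}$. By Radford's theorem \cite{Radford}, \cite[Theorem 6.1]{Reu}, the ordinary shuffle product of all the Lyndon factors of $u$ equals $(\prod n_l!)\,u$ plus lexicographically smaller words. All coefficients are non-negative. It follows that no shuffle of $u$ and $u'$ exceeds $u\circ u'$, and that $u\circ u'$ arises in at most $\prod\binom{n_l+n_l'}{n_l}$ ways. Moving whole Lyndon factors already accounts for this many. Hence the coefficient of $u\circ u'$ in the quantum product is
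\begin{equation}\label{leading}
\prod_{l<l'}\sigma(l,l')^{n_ln'_{l'}}\prod_l\binom{n_l+n_l'}{n_l}_{\sigma(l,l)},
\end{equation}
where the last factors are Gaussian binomial coefficients.

Suppose that $u_1<u_2$ contain the same letters. Substituting $u_2$ for $u_1$ in the shuffle $u_1\circ u'$ shows that $u_1\circ u'<u_2\circ u'$. We may therefore filter the bar complex by the $\circ$-product of its entries, and only the terms \eqref{leading} survive in the associated graded complex.

The resulting algebra is a twisted tensor product, over $l$, of algebras with basis $(l^n)_{n\geq0}$ and Gaussian binomial structure constants. If $o=1$, this factor is $\C[T]$. If $o\geq2$, the Lucas theorem for Gaussian binomials shows that it is $\C[T]/(T^o)\otimes\C[T']$, with $T=l$ and $T'=l^o$. The Koszul resolution for a polynomial ring and the periodic resolution for $\C[T]/(T^o)$ give the series $P_l$. For the second statement, $M_w$ is free over the factor $\C[T]/(T^2)$ belonging to $w$, so that factor contributes $1$.
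\end{proof}

\subsection{Exceptional hooks}
Call a hook $w$ \emph{exceptional} if it does not contain $\ld$ and $\sigma(w,w)=-1$. This means that
\[
w=\la^i\lc\ \text{ with }\zeta^i=1,\qquad\text{or}\qquad w=[\la^{i-1}\lb]\lc\ \text{ with }\zeta^i=-1.
\]
The slope of $w$ is $1/i$, and each slope has at most one exceptional hook. The factor $P_w$ may be infinite, and the next lemma allows us to avoid it.

\begin{lemma}\label{square}
Let $\zeta^2\neq1$, and let $w$ be an exceptional hook of slope $s$. Then
\[
P_{\fA_s}\leq(1+z\wt(w))\,P_{\fA_s}(M_w,\C).
\]
\end{lemma}

\begin{proof}
We first show that $w*w\neq0$. Note that $i\geq2$.

If $w=\la^i\lc$, consider the word $\la^{i+1}\lc\la^{i-1}\lc$. One copy of $w$ supplies the first $\lc$, and the other copy supplies exactly one of the $i+1$ letters before it. The weight of the interleaving is $\zeta$ if the first $\lc$ comes from the left copy, and $-\zeta^i$ otherwise. So the coefficient of this word is $(i+1)(\zeta-1)\neq0$.

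If $w=[\la^{i-1}\lb]\lc$, consider $\la^i\lb\lc\la^{i-2}\lb\lc$. The copy which supplies the first $\lc$ also supplies the first $\lb$, and the other copy supplies one of the first $i$ letters. The two weights are now $\zeta$ and $\zeta^i$. So the coefficient is $i(\zeta-1)\neq0$.

Next, the only monomials of $\fA_s$ with one $\lc$ and no $\ld$ are $\la^i\lc$ and $[\la^{i-1}\lb]\lc$. Counting the letters $\lb$ shows that if two non-empty monomials of $\fA_s$ have total degree $2\deg(w)$, then both equal $w$. Choose a linear form on the component of degree $2\deg(w)$ which takes the value $1$ at $w*w$. We obtain an algebra homomorphism $\fA_s\to\C[T]/(T^3)$ by sending $w$ to $T$, using $T^2$ times this form in degree $2\deg(w)$, and sending all other components of positive degree to zero.

The ideal $(T)$ of $\C[T]/(T^3)$ is a shifted copy of $M_w$, and the quotient by $(T^2)$ is $M_w$. By naturality, the map $\partial$ in \eqref{les} factors through the connecting map of $0\to(T)\to\C[T]/(T^3)\to\C\to0$. Bounding the kernel and the image of $\partial$ gives
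\[
\dim\Tor_j(\C,\C)_\nu\leq\dim\Tor_j(M_w,\C)_\nu+\dim\Tor_{j-1}(M_w,\C)_{\nu-\deg(w)},
\]
and we sum over $j$ and $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poincare}]
We have $P_{\fA_\infty}(M_\lc,\C)=1+z\eta$, and $P_{\fA_\infty}=(1+z\eta)/(1-zy)$ if $zy<1$. The same holds for $\fA_0$, with $x_1,x_2$ in place of $\eta,y$. By Lemmas \ref{slopes} and \ref{lyndon}, it remains to consider $\prod_lP_l$ over $l\in\bigcup_s\mathcal W_s$.

These $l$ are distinct concatenations of hooks, so $\sum_l\wt(l)\leq\sum_{k\geq1}\Theta^k<\infty$. Thus $P_l=1+O(\wt(l))$ for all but finitely many $l$, and the product is finite provided that $q\wt(l)^o<1$ whenever $o\geq2$. If $l$ consists of $k$ hooks, then $q\wt(l)^o\leq qr^{ko}$. This settles the case $r<q^{-1/2}$.

If $r<q^{-1/3}$, only $k=1$ and $o=2$ remain. Hooks containing $\ld$ satisfy the condition by the choice of $\eta$. For an exceptional hook $w$, Lemmas \ref{lyndon} and \ref{square} allow us to replace $P_w$ by $(1+z\wt(w))(1+z\wt(w)^2)$. The product is then finite.
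\end{proof}

\section{The proof of Theorem \ref{charsum}}\label{proofcharsum}

Put $\tilde p(\nu;M,M')=z^{-\beta-\gamma}p_\fA(\nu;M,M')$, which is zero if an entry of $\nu$ is negative. By Lemma \ref{bar},
\begin{equation}\label{normal}
\cB_\zeta(\nu)=z^{\alpha+\delta}q^{\beta+\gamma}\,\tilde p(\nu;\C,\C).
\end{equation}
Let $e_\lb,e_\lc$ be the degrees of $\lb,\lc$. The sequences \eqref{les} give
\begin{align}
|\tilde p(\nu;\C,M')-\tilde p(\nu-e_\lc;\C,M')|&\leq z\,\tilde p(\nu;M_\lc,M'),\label{stepc}\\
|\tilde p(\nu;\C,\C)-\tilde p(\nu-e_\lb;\C,\C)|&\leq z\,\tilde p(\nu;\C,M_\lb),\label{stepb}\\
\tilde p(\nu;\C,M_\lb)&\leq\tilde p(\nu;\C,\C)+\tilde p(\nu-e_\lb;\C,\C).\label{cone}
\end{align}
The constant $C$ may increase from line to line.

First take $\zeta=1$ and the weights $x_1=x_2=y=1/z$. They satisfy \eqref{domain} because $z>2$, and $r=1/q$. Summing \eqref{stepc} and \eqref{stepb} downwards and applying Proposition \ref{poincare}, we get
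\[
\tilde p(\nu;\C,\C)\leq z^2\sum_{\beta',\gamma'}\tilde p\big((\alpha,\beta',\gamma',\delta);M_\lc,M_\lb\big)\ll C^\delta z^\alpha.
\]
Hence
\begin{equation}\label{trivialsystem}
\cB_1(\nu)\ll C^\delta q^{\alpha+\beta+\gamma}.
\end{equation}

Now let $\zeta$ have order $\ell$, and let $x_1,x_2,y$ be as in the theorem. After increasing $x_2$ and $y$ slightly, we may assume that neither equals $1/z$. Set
\[
W_1=C^\delta x_1^{-\alpha}(zx_2)^{-\beta}(zy)^{-\gamma},\qquad W_2=C^\delta z^{-\alpha}q^{(\alpha+\beta)/\ell-\beta}.
\]
Let $M'=M_\lb$ if $zx_2>1$, and $M'=\C$ otherwise. We claim that for all $\nu$,
\begin{equation}\label{claim}
\tilde p(\nu;\C,M')\ll W_1+W_2.
\end{equation}
If $zy<1$, this follows from Proposition \ref{poincare}. If $zy>1$, the proposition gives $\tilde p(\nu;M_\lc,M')\ll W_1$, and $W_1$ decays geometrically in $\gamma$. For $\gamma>\alpha+\beta$, Lemma \ref{stable}(i) together with \eqref{normal}, \eqref{cone} and \eqref{trivialsystem} gives $\tilde p(\nu;\C,M')\ll W_2$. Since $W_2$ does not depend on $\gamma$, summing \eqref{stepc} upwards in $\gamma$ proves \eqref{claim}.

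If $zx_2>1$, we next sum \eqref{stepb} upwards in $\beta$. Both $W_1$ and $W_2$ decay geometrically in $\beta$. Since $\ell\nmid\gamma+2\delta$, Lemma \ref{stable}(ii) shows that $\tilde p(\nu;\C,\C)=0$ for large $\beta$. In every case we conclude that $\tilde p(\nu;\C,\C)\ll W_1+W_2$. The theorem follows from \eqref{normal} and Lemma \ref{deligne}. \qed

\section{Type II sums}\label{typeII}

In this section we prove Theorem \ref{bilinear}.

\subsection{Reduction to a trilinear form}
Apply reciprocity and \eqref{poisson} to the sum over $c$. The zero frequency occurs only if $ab$ is an $\ell^{\text{th}}$ power, and contributes $O(XN^{1/3+\varepsilon})$.

In the other terms, let $E$ be the square-full part of $ab$. Replace $a,b$ by $E_1a,E_2b$, where $E_1E_2=E$ and the new product $ab$ is square-free and coprime to $E$. Write the dual variable as $Fw$, where $w$ is square-free and coprime to $DEF$, and every prime $\pi\mid F$ satisfies $\pi\mid DE$ or $\pi^2\mid F$. Then
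\[
G(Fw,Eab)=G(F,E)\,|ab|^{1/2}\,\ochi_E(w)\,\chi_E(ab)^2\,\ochi_{Fw}(ab)\,g(ab).
\]
The right side vanishes unless the conditions on $ab$ hold, so we may drop them. For fixed $E_1,E_2,F$ and $\deg(w)$, we are left with
\[
T=\sum_{|a|=A_1}\sum_{|b|=B_1}\sum_{\substack{|w|=V_1\\(w,DEF)=1}}\rho(E_1a)\lambda(E_2b)\mu^2(w)\ochi_E(w)\,\chi_{DE}(ab)^2\,\ochi_{Fw}(ab)\,g(ab),
\]
where $A_1=A/|E_1|$, $B_1=B/|E_2|$ and $V_1\leq V/|F|$. It suffices to prove that
\begin{equation}\label{goal}
|T|^2\ll N^\varepsilon A_1B_1V_1\Delta.
\end{equation}
Indeed, the non-zero frequencies then contribute
\[
\ll N^\varepsilon X(V\Delta)^{1/2}\sum_{E,F}\frac{|(E,F)|^{1/2}}{|EF|^{1/2}}\ll N^\varepsilon(XN\Delta)^{1/2}.
\]
Here we used that $\sum|E|^{-1/2}\ll N^\varepsilon$ over square-full $E$ with $|E|\leq N$, and that only $O(N^\varepsilon)$ polynomials of norm at most $N$ have all their prime factors in $DE$.

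\subsection{The general case}
By \eqref{twisted}, the variable $a$ interacts with $b$ and $w$ only through $\chi_b^2\ochi_w(a)$. Also, $bw$ is square-free in every non-zero term. Apply Cauchy--Schwarz with $a$ outside, and expand the square. Since $\ell\geq3$, the character $\chi_b^2\ochi_w\ochi_{b'}^2\chi_{w'}$ can be principal only if $bw=b'w'$. By \eqref{lindelof},
\[
|T|^2\ll N^\varepsilon A_1B_1V_1\big(A+A^{1/2}BV\big).
\]
This gives \eqref{goal} if $B\leq N^{1/3}$.

Alternatively, apply Cauchy--Schwarz with both $a$ and $w$ outside, and extend both to all monic polynomials of their degrees. For distinct square-free $b,b'$, the bound \eqref{lindelof} applies to both outer sums. Hence
\[
|T|^2\ll N^\varepsilon A_1B_1V_1\big(AV+B(AV)^{1/2}\big),
\]
which gives \eqref{goal} if $N^{1/3}<B\leq N^{1/2}$.

\subsection{The case $\ell=3$}
Let $\lambda$ be standard. Suppose that $\xi$ is non-principal modulo $Q$, that every prime factor of $u$ divides $Q$, and that $|u|,|Q|,q^j\leq N^{O(1)}$. Then
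\begin{equation}\label{standard}
\sum_{b\in\cH_j}\lambda(ub)\xi(b)\ll N^\varepsilon q^{j/2}.
\end{equation}
For each factor $\lambda_i$, this follows from \eqref{weil} and \eqref{lindelof}. For $\lambda_1*\lambda_2$, split $u=u'u''$ and $b=b'b''$, and remove the condition $(b',b'')=1$ by M\"obius inversion. A common divisor $u_0$ contributes $O(N^\varepsilon q^{j/2}/|u_0|)$, which proves \eqref{standard}.

Put $R=DEF$, $Y=B_1V_1$, $\vartheta(w)=\chi_{DF}(w)\overline{g(w)}$, and
\[
\kappa(f)=\mu^2(f)\sum_{\substack{bw=f\\|b|=B_1,\ |w|=V_1}}\lambda(E_2b)\vartheta(w).
\]
Since $\chi^2=\ochi$, equation \eqref{twisted} gives $\mu^2(w)\ochi_w(ab)g(ab)=\overline{g(w)}\,g(a)g(bw)\ochi_{bw}(a)$. Cauchy--Schwarz in $a$ then gives $|T|^2\ll N^\varepsilon A_1Z$, where
\[
Z=\sum_{|a|=A_1}\Big|\sum_{|f|=Y}\kappa(f)g(f)\ochi_f(aR)\Big|^2.
\]

The diagonal terms of $Z$ contribute $O(N^\varepsilon A_1Y)$. In the others, write the two variables as $Kf_1$ and $Kf_2$ with $(f_1,f_2)=1$. The character $\xi=\ochi_{f_1}\chi_{f_2}$ is primitive, non-principal and trivial on $\F_q^*$. The summand vanishes unless $(K,aR)=1$, and then it equals
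\[
\kappa(Kf_1)\overline{\kappa(Kf_2)}\,g(f_1)\overline{g(f_2)}\,\xi(aKR).
\]
Remove the condition $(a,K)=1$ by a M\"obius sum over $J\mid K$, and apply \eqref{poisson} to the sum over $a$. By the Chinese remainder theorem and reciprocity,
\[
G(h,\xi)=\overline\xi(h)\,\overline{g(f_1)}g(f_2)\,Y/|K|,
\]
so the Gauss sums cancel. Finally, remove the condition $(f_1,f_2)=1$ by a M\"obius sum over $K'$. We obtain
\begin{equation}\label{dispersion}
Z\ll N^\varepsilon A_1Y+\sum_{|KK'|\leq Y}\ \sum_{J\mid K}\frac{A_1|K|}{Y|J|}\sum_{|h|<H}|W(KK',h')|^2,
\end{equation}
where
\[
H=\frac{Y^2|J|}{A_1|K|^2},\qquad h'=h(JKR)^2,\qquad W(u,h')=\sum_f\kappa(uf)\chi_f(h').
\]
Opening $\kappa$, and separating $b$ from $w$ by a M\"obius sum over $u_0$, gives
\[
|W(u,h')|\leq\sum_{u_1u_2=u}\ \sum_{|u_0|\leq N}|W'|\,|W''|,
\]
with
\begin{align*}
W'&=\sum_{|b|=B_1/|u_0u_1|}\mu^2(u_0ub)\,\lambda(E_2u_0u_1b)\,\chi_{h'}(b),\\
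W''&=\sum_{|w|=V_1/|u_0u_2|}\mu^2(u_0uw)\,\vartheta(u_0u_2w)\,\chi_{h'}(w).
\end{align*}

Suppose first that $h'$ is not a cube. Then \eqref{standard} gives $|W'|^2\ll N^\varepsilon B_1/|u_0u_1|$. Expanding the square and using \eqref{lindelof} on the sum over $h$ gives
\[
\sum_{|h|<H}|W''|^2\ll N^\varepsilon\frac{V_1}{|u_0u_2|}\big(H+H^{1/2}V_1\big).
\]
By Minkowski's inequality, these $h$ contribute $O\big(N^\varepsilon Y|u|^{-1}(H+H^{1/2}V_1)\big)$ to $\sum_h|W(u,h')|^2$. Their total contribution to \eqref{dispersion} is $O\big(N^\varepsilon Y(Y+A_1^{1/2}V_1)\big)$.

There are $O(H^{1/3})$ values of $h$ for which $h'$ is a cube. For these we bound $W'$ trivially. Since $\vartheta(u_0u_2w)=\vartheta(u_0u_2)\,\overline{g(w)}\,\chi_{DFu_0u_2}(w)$, the bound \eqref{kubota} gives
\[
W''\ll N^\varepsilon V_1^{5/6}|DF|^{1/12}|u_0u_2|^{-3/4}.
\]
Hence $W(u,h')\ll N^\varepsilon B_1V_1^{5/6}|DF|^{1/12}|u|^{-3/4}$, and the contribution to \eqref{dispersion} is
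\[
\ll N^\varepsilon Y(A_1B_1)^{2/3}V_1^{1/3}|DF|^{1/6}\sum_{K,K'}|K|^{-7/6}|K'|^{-3/2}.
\]
As $V_1\leq V/|F|$, we have shown that
\[
Z\ll N^\varepsilon Y\big(A+BV+A^{1/2}V+N^{2/3}V^{1/3}|D|^{1/6}\big).
\]
Both $B$ and $A^{1/2}$ are at most $N^{1/2}$, so \eqref{goal} holds. This completes the proof of Theorem \ref{bilinear}. \qed

\section{The proofs of Theorems \ref{main} and \ref{traces} and Corollary \ref{cor}}\label{proofs}

\subsection{Setup}
We begin with Theorem \ref{traces}, where we may assume that $v'>1$ and that $d$ is large. Let
\[
\Psi(n)=\sum_{c\in\cH_d}\sum_{f\in\cM_n}\Lambda(f)\chi_c(f).
\]
The square-free polynomials coprime to $\pi$ have generating series $\frac{1-qu^2}{(1-qu)(1+u^{\deg(\pi)})}$. So for $\ell\mid k$, uniformly in $\pi$,
\[
\sum_{c\in\cH_d}\chi_c(\pi^k)=\frac{|\cH_d|}{1+|\pi|^{-1}}+O(q^{d/2}).
\]
By \eqref{lindelof}, the remaining $f$ contribute $O(q^{n+d/2+\varepsilon d})$ to $\Psi(n)$. This proves the theorem for $n\leq d/2$.

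For $n>d/2$, the main term is at most $q^{n/3}$ and is absorbed by the error. We must therefore show that
\begin{equation}\label{target}
\Psi(n)\ll q^{d+n/2-\theta d}\qquad(d/2<n\leq v'd).
\end{equation}
Let $\varepsilon_0>0$ be small. Since $\ell\nmid d$, the character attached to any polynomial of degree $d$ is non-principal. By \eqref{weil},
\begin{equation}\label{sieve}
\Psi(n)=\sum_{\delta\leq\varepsilon_0d}\ \sum_{D\in\cM_\delta}\mu(D)\sum_{c\in\cM_{d-2\delta}}\sum_{f\in\cM_n}\Lambda(f)\chi_{cD^2}(f)+O\big(d\,q^{d+n/2-\varepsilon_0d}\big).
\end{equation}

\subsection{The range $v'<v_q$}
By \eqref{vq}, we can choose $0<r<q^{-1/3}$ and $0<x<1-2r$ with $x^{v'-1}r\sqrt q>1$. Since $\Lambda=\mu*\deg$, the sum in \eqref{sieve} equals
\[
\sum_{\delta\leq\varepsilon_0d}\ \sum_{\beta\leq n}\beta\,S(n-\beta,\beta,d-2\delta,\delta).
\]
Apply Theorem \ref{charsum} with $x_1=x_2=x$ and $y=r/x$. As $x^{-n}y^{-d}\leq(x^{v'-1}r)^{-d}$, the sum is
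\[
\ll d^3e^{O(\varepsilon_0d)}\,q^{d+n/2}\Big((x^{v'-1}r\sqrt q)^{-d}+q^{-d/12}\Big).
\]
Taking $\varepsilon_0$ small in terms of $x$, $r$ and $v'$ proves \eqref{target}.

\subsection{The ranges $v'<6/5$, and $v'<4/3$ for $\ell=3$}
Since $v_q>1$, the previous case allows us to assume that $n\geq d$. Let $U=n-d+\lceil\varepsilon_0d\rceil$. For small $\varepsilon_0$ we have $U<d/3$. Vaughan's identity reads
\[
\Lambda=\Lambda_{\leq U}+\mu_{\leq U}*\deg-\mu_{\leq U}*\Lambda_{\leq U}*1+\mu_{>U}*\Lambda_{>U}*1,
\]
where the subscripts restrict the degree. Using $\mu*\Lambda=-\mu\cdot\deg$, we find that on $\cM_n$,
\begin{equation}\label{vaughan}
\Lambda=n\,(\mu_{\leq U}*1)-(\mu_{\leq U}*\Lambda_{\leq U})_{>U}*1+\mu_{>U}*(\Lambda_{>U}*1).
\end{equation}

The first term contributes to \eqref{sieve} the sums $n\,S(\alpha,n-\alpha,d-2\delta,\delta)$ with $\alpha\leq U$. The sum over $b$ vanishes by orthogonality if $n-\alpha\geq d$. We may thus assume that $\alpha<d/3$ and that $\beta$ and $\gamma$ are both $d+O(\varepsilon_0d)$.

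Since $q\geq7$, we have $(1-q^{-1/3})\sqrt q>1$. So we can choose $0<r<q^{-1/3}$ and $0<x_1<1-r$ with $x_1^{1/3}r\sqrt q>1$. Take $y>0$ so small that $x_1(1+y)+r<1$ and $x_1y<r$, and put $x_2=r/y$. Theorem \ref{charsum} bounds each of these Type I sums by
\[
\ll d\,e^{O(\varepsilon_0d)}\,q^{d+n/2}\Big((x_1^{1/3}r\sqrt q)^{-d}+q^{-d/6}\Big),
\]
which is acceptable for small $\varepsilon_0$.

Each of the other two terms in \eqref{vaughan} is a convolution of two standard functions, and both variables have degree greater than $U$. Fix these degrees and $D$, and apply Theorem \ref{bilinear} with $N=q^n$ and $X=q^{d-2\delta}$. Then $A\leq q^{(1-\varepsilon_0)d}$. Up to factors $q^{O(\varepsilon_0d)}$, the other terms of $\Delta$ are at most
\[
q^{(5v'/3-1)d}+q^{(5v'/4-1/2)d}\quad\text{in general},\qquad q^{(3v'/2-1)d}+q^{(v'-1/3)d}\quad\text{for }\ell=3.
\]
The exponents are less than $d$ when $v'<6/5$ and $v'<4/3$, respectively. So $\Delta\ll q^{(1-\varepsilon_0)d}$ for small $\varepsilon_0$. Summing over the degrees and over $D$, the Type II terms contribute
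\[
\ll q^{\varepsilon d}\big(q^{d+n/3}+q^{d+n/2-\varepsilon_0d/2}\big).
\]
This proves \eqref{target}, and with it Theorem \ref{traces}. \qed

\subsection{Proof of Theorem \ref{main}}
The explicit formula \cite[Section 7.1]{DFL} gives
\[
\langle\Sigma(\phi,\chi_c)\rangle_{\mathcal F_\ell(d)}=\widehat\phi(0)-\frac{1}{d-1}\sum_{n\geq1}\widehat\phi\Big(\frac n{d-1}\Big)\frac{\Psi(n)+\overline{\Psi(n)}}{q^{n/2}\,|\cH_d|}.
\]
The support of $\widehat\phi$ lies in $[-v',v']$ for some $v'<v$. Inserting Theorem \ref{traces} gives the stated formula. The sum over $\pi$ and $k$ is $O(1)$, because $\ell\geq3$. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $\phi$ be the square of the Fourier transform of a smooth, even, non-negative function of integral $1$, supported in $(-v/2,v/2)$ and close to $1/v$ there in $L^2$. Then $\phi\geq0$, $\phi(0)=1$, the support of $\widehat\phi$ lies in $(-v,v)$, and $\widehat\phi(0)<1/v+\varepsilon$. We have $\Sigma(\phi,\chi_c)\geq0$ always, and $\Sigma(\phi,\chi_c)\geq1$ if $L(1/2,\chi_c)=0$. By Theorem \ref{main}, the proportion of vanishing is at most $1/v+\varepsilon+O(1/d)$. The numerical statements follow from Remark \ref{size}. \qed

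\end{document}
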